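# Intuitionistic modal and tense logics from IK to IS4 are Tower-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of the standard intuitionistic modal logics. The logics IK, IK4 and IS4, the extensions of IK by T, B and D, and the tense versions of all of these are TOWER-complete. The lower bound proves the conjecture that IK is not elementary. The upper bound shows that IK4 and IS4 are primitive recursive, and its proof does not use Kruskal's theorem. It also gives decidability and the finite model property for the transitive tense logics. Finally, IS5 is EXPSPACE-complete.

## 1. Introduction

We study the intuitionistic modal logics of Fischer Servi [7], Plotkin and Stirling [14] and Simpson [18], and the tense logics of Ewald [4]. Let Λ be a set of conditions on the modal relation, chosen from T (reflexive), B (symmetric), D (serial) and 4 (transitive). Write IKt[Λ] for the tense logic of the birelational models satisfying Λ, and IK[Λ] for its fragment without past modalities. Thus IK = IK[∅], IK4 = IK[4], IS4 = IK[T,4] and IS5 = IK[T,B,4].

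**Previous results.**

- For Λ ⊆ {T,B,D}, Simpson [18] proved IK[Λ] decidable; see also Grefe [11]. Lyon [12] proved decidability and the finite model property for IKt[Λ]. He asked whether the complexity of his procedure can be reduced, and pointed to the transitive logics as the next problem.
- Piazza [13] proved IK4 decidable. Girlando, Kuznets, Marin and Straßburger [9], correcting an earlier paper with Morales, proved decidability and the finite model property for IS4 and IK4. Fernández-Duque [5] gave a model-theoretic proof for IK4. He remarks that Kruskal's theorem occurs in all known proofs and "is likely to be required in some sense". We know of no earlier primitive recursive bound for these logics, and no decidability proof for their tense versions.
- The best lower bound we know of is PSPACE-hardness, inherited from intuitionistic logic [19]. Gao and Olivetti [8] record the conjecture that IK is non-elementary and list its lower bound as open. Rybakov and Shkatov [15] list the complexity of both IK and IS5 as unresolved.

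Put tow(−1) = 0 and tow(k+1) = 2^tow(k). TOWER is the class of problems decidable in time tow(e(n)) for some elementary function e. Hardness is under elementary reductions [16].

**Theorem 1.** *Let Λ ⊆ {T,B,D} or Λ ⊆ {T,D,4}. Then IK[Λ] and IKt[Λ] are TOWER-complete. More precisely:*

*(a) Every set of formulas that contains IK and is contained in IKt[T,B], in IKt[T,4], or in the intuitionistic Gödel–Löb logic IGL is TOWER-hard.*

*(b) There is an elementary function e such that every φ ∉ IKt[Λ] has a countermodel satisfying Λ with at most tow(e(|φ|)) worlds.*

Membership in TOWER follows from (b) by exhaustive search. By (a), none of these logics has an elementary decision procedure or an elementary bound on countermodels.

**Theorem 2.** *IS5 is EXPSPACE-complete.*

IS5, also called MIPC, is the one-variable fragment of intuitionistic predicate logic.

**Methods.** The lower bound uses Stockmeyer's nested counters [20], as Göller, Jung and Lohrey did for classical product logics [10]. It views proof search as a machine with write-once memory, as in [17]. The obstacle is that intuitionistic truth persists, so a marker can never be erased. The new ingredient is a pair of disjunctive clauses that lets the machine use a marker without keeping it.

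The upper bound combines maximal witnesses in the style of Fine [6, 5] with the folding of repetitions into clusters, as in [9]. We choose the witnesses so that the first repetition can already be folded. This gives an elementary bound on the depth of the trees involved.

## 2. Preliminaries

Formulas are built from atoms and ⊥ using ∧, ∨, → and the modalities □ = [+], ◇ = ⟨+⟩, ■ = [−], ◆ = ⟨−⟩. The letters δ and ε range over the *directions* + and −.

A *model* is a tuple (W, ≤, R, V) in which ≤ is a preorder and each V(p) is upward closed. Writing R₊ for R and R₋ for its converse, we require:

> (C) If x ≤ x′ and x R_δ y, then x′ R_δ y′ for some y′ ≥ y.

Write x ≪_δ y if x ≤ x′ R_δ y for some x′. The propositional connectives have their intuitionistic meaning, and

- x ⊨ ⟨δ⟩A iff y ⊨ A for some y with x R_δ y;
- x ⊨ [δ]A iff y ⊨ A for all y with x ≪_δ y.

Truth persists along ≤. IGL [3] is the modal logic of the transitive models with no infinite ascending ≪₊-chain.

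Suppose h maps a finite tree with oriented edges homomorphically into (W,R), and h(x) ≤ v. Applying (C) outward from x gives a homomorphism h′ ≥ h with h′(x) = v. We call this *lifting*.

## 3. The lower bound

### 3.1 Programs

Fix H ≥ 1. A *store* is a finite rooted tree of height at most H whose nodes carry sets of *marks*. The *level* of a node is H minus its depth. Write S ⊆ S′ if S′ arises from S by adding nodes and marks, and S+m(x) for S with the mark m added at x.

A *program* has finitely many states, each with a *stratum* σ(q) ∈ ℕ, and finitely many rules, each with a head state q. The relation S,x ⊢ q is the least relation closed under the rules of the program. The possible rules are listed below. The last column is explained in §3.2.

| Rule | S,x ⊢ q holds if | Clause |
|---|---|---|
| halt | always | q |
| read m | x has the mark m | m → q |
| and q′, q″ | S,x ⊢ q′ and S,x ⊢ q″ | q′ ∧ q″ → q |
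| write m, q′ | S+m(x), x ⊢ q′ | (m → q′) → q |
| new q′ | S′,y ⊢ q′, where the store S′ is S with a new unmarked child y of x | □ₖq′ → q |
| down q′ | S,y ⊢ q′ for some child y of x | ◇ₖq′ → q |
| up q′ | S,y ⊢ q′ for the parent y of x | q′ → □ₖq |
| jump a, s, q′ | for some node y, both S+a(x), y ⊢ s and S,y ⊢ q′ | (J1)–(J3) |

All states in a rule must have stratum at most σ(q). The *test* s of a jump must have stratum strictly below σ(q). Note that the test sees the mark a, while the continuation q′ does not.

The program *accepts* if its initial state q₀ holds at the root of the unmarked one-node store S₀. Induction on derivations gives *monotonicity*: if S,x ⊢ q and S ⊆ S′, then S′,x ⊢ q.

### 3.2 From programs to formulas

Treat states and marks as atoms, and take further atoms ℓ₀, …, ℓ_{H−1}. For k ≥ 1 put

□ₖA = □(ℓₖ₋₁ → A),  ◇ₖA = ◇(ℓₖ₋₁ ∧ A).

Each jump rule J gets two atoms e₀, e₁ of its own, called *flags*, and the clauses

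- (J1) q′ → (s → e₀) ∨ (s → e₁);
- (J2) (a → e₀) ∨ (a → e₁) → q;
- (J3) eᵢ → □ₖeᵢ and ◇ₖeᵢ → eᵢ, for i = 0, 1.

Let Γₖ be the conjunction of the clauses of all rules, omitting clauses with modalities when k = 0. Define

Θ₀ = Γ₀,  Θₖ = Γₖ ∧ □ₖΘₖ₋₁,  Φ = Θ_H → q₀.

The size of Φ is polynomial in H and the size of the program.

**Proposition 3.1.** *If the program accepts, then Φ ∈ IK. Otherwise Φ fails in a reflexive symmetric model, in a reflexive transitive model, and in an IGL model. If moreover H = 1, it fails in a model where R is an equivalence relation.*

*Proof.* **Acceptance implies validity.** Fix a model. A *placement* of S is a map h: S → W such that:

- h(x) R h(y) whenever y is a child of x;
- if x has level k, then h(x) satisfies Θₖ, the marks of x, and (for k < H) ℓₖ.

A lift of a placement is a placement. We show by induction on derivations that S,x ⊢ q implies h(x) ⊨ q for every placement h. The cases halt, read, and, down and up are immediate.

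*Write.* Let v ≥ h(x) satisfy m. Lift h to h′ with h′(x) = v. Then h′ places S+m(x), so v ⊨ q′. Hence h(x) ⊨ m → q′, and the clause gives q.

*New.* Let x have level k, and let h(x) ≪₊ u ≤ v with v ⊨ ℓₖ₋₁. By (C), some w ≥ h(x) has w R v. Lift h so that x goes to w, and send the new child to v. Since w ⊨ □ₖΘₖ₋₁, this is a placement, so v ⊨ q′. Hence h(x) ⊨ □ₖq′.

*Jump.* By induction h(y) ⊨ q′, so (J1) gives an i with h(y) ⊨ s → eᵢ. Let v ≥ h(x) satisfy a, and lift h to h′ with h′(x) = v. Then h′ places S+a(x), so h′(y) satisfies s and hence eᵢ. By (J3), eᵢ spreads along the tree to v. Thus h(x) ⊨ a → eᵢ, and (J2) gives q.

Every world satisfying Θ_H is a placement of S₀. So Φ is valid if the program accepts.

**The countermodel.** Suppose the program does not accept. A *history* is a finite sequence of moves starting at (S₀, j₀), where j₀ is the largest stratum. From (S,j) there are two kinds of move.

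- An *extension* leads to (S′,j), for any S′ ⊇ S.
- Let J be a jump rule with head q and mark a, and let i ∈ {0,1}. If σ(q) ≤ j and S,x ⊬ q, the *call (J,i) at x* leads to (S+a(x), σ(q)−1).

The worlds are the pairs (π,x), where x is a node of the last store of the history π. Put (π,x) ≤ (π′,x) if π is a prefix of π′, and (π,x) R (π,y) if y is a child of x. For π ending at (S,j), the valuation at (π,x) is as follows.

- Marks and the atoms ℓₖ describe the marks and the level of x in S.
- A state q is true iff σ(q) > j or S,x ⊢ q.
- The flag eᵢ of J is false iff some history with prefix π, possibly π itself, ends with a call (J,i).

Condition (C) holds and the valuation is persistent. We check that Γₖ holds at every world of level k.

Consider a rule other than a jump. If σ(q) > j, then q is true at all nodes from π onward. Otherwise every state of the rule means ⊢, both at π and after extension moves, and the clause follows from the rule. For write and new, apply the antecedent to the extension that adds the mark or the child. For up, use monotonicity.

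(J3) holds because flags do not depend on the node.

For (J2), suppose q is false at (π,x). Then both calls (J,0) and (J,1) at x are possible. They refute a → e₀ and a → e₁ respectively.

For (J1), suppose q′ is true at (π,y). If σ(q) > j, no call of J can occur after π. At least one flag of J is then true, and we are done.

So let σ(q) ≤ j. Then S,y ⊢ q′. If s → e₀ failed at (π,y), then by persistence s would hold at some (π′,y), where π′ has prefix π and ends with a call (J,0). Since σ(q)−1 < j, we have π′ ≠ π. The call was therefore made from a store S′ ⊇ S, at a node x with S′,x ⊬ q. As σ(s) ≤ σ(q)−1, the truth of s means S′+a(x), y ⊢ s. Monotonicity gives S′,y ⊢ q′. The jump rule now gives S′,x ⊢ q, a contradiction.

Thus Θ_H holds at the initial world and q₀ fails there.

Finally, replace R by its reflexive symmetric, reflexive transitive, or transitive closure. When H = 1 we may also take its equivalence closure. Condition (C) still holds, and the successors of level k−1 of a node of level k are still its children. So Φ still fails. The transitive closure gives an IGL model, because levels decrease along ≪₊. ∎

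### 3.3 Counting to a tower

The following problem is TOWER-hard, directly from the definition of the class. Given a deterministic Turing machine and h in unary, does the machine accept the empty input within tow(h) tape cells? We construct a program for it with H = h+2.

For k ≤ h+1, a *k-word* is a word of length tow(k−1). We use four relations on k-words: *eq* (equality), *next*, *first* and *last*.

- For k ≤ h, a k-word is binary and denotes a *value* below tow(k). Here *next* is successor, *first* means value 0, and *last* means value tow(k)−1.
- For k = h+1, the alphabet is that of machine configurations. Here *next* is the step relation, *first* means initial, and *last* means accepting.

We regard *first* and *last* as binary relations that ignore one argument. Each relation is recognized by a finite automaton of polynomial size that reads two words in parallel.

Letters are marks. Every node of level 0 is *complete* and represents the empty word. A node of level k, where 1 ≤ k ≤ h+1, is *complete* if:

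- all its children are complete;
- for each i < tow(k−1), exactly one child of value i carries a letter, and it carries just one.

The node then represents the k-word with that letter at position i. We also use auxiliary marks aₖ and bₖ.

**Lemma 3.2.** *For each k ≤ h+1 and each of the four relations ρ there is a state s(k,ρ) of stratum k with the following property. Let x and y be complete nodes of level k in S, possibly equal. Suppose x is the only node marked aₖ, and no node is marked bₖ, or aⱼ or bⱼ with j < k. Then S,y ⊢ s(k,ρ) iff ρ holds of the words of x and y.*

*Proof.* For k = 0, give the state a halt rule iff ρ holds of two empty words. For k ≥ 1 we use two macros at nodes of level k−1.

- *Check ρ′.* In a separate conjunct, write aₖ₋₁ and enter s(k−1,ρ′).
- *Jump along ρ′ below m.* Jump with the mark aₖ₋₁. The test, of stratum k−1, is the conjunction of s(k−1,ρ′) with "move up and read m".

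Neither macro leaves a mark in the continuing computation. The routine s(k,ρ) keeps a state of the automaton for ρ in its finite control, and runs as follows.

1. Write bₖ, move down, and check *first*.
2. Read a letter c′. Jump along *eq* below aₖ and read a letter c. Feed (c,c′) to the automaton.
3. Either check *last* and halt, provided the automaton accepts, or jump along *next* below bₖ and return to step 2.

The test on the parent confines each jump to children of x or y. These are complete, so the induction hypothesis applies to every macro. Hence a successful run reads exactly the two words, position by position, and such a reading is always possible. ∎

Now define routines Buildₖ, of stratum H, to be started at a new node of level k. Build₀ does nothing. For 1 ≤ k ≤ H, Buildₖ runs as follows.

1. Any number of times: create a child, run Buildₖ₋₁ there, and move up.
2. Move down and check *first*.
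3. Write any letter of the alphabet of k-words (a dummy letter if k = H). Then either check *last*, move up and finish, or jump along *next* to a sibling and repeat step 3.

The last jump uses the mark aₖ₋₁. Its test is the conjunction of s(k−1,*next*) with "move up, move down and read aₖ₋₁". Each routine Buildₖ₋₁ is called from only one place, so no stack is needed. The program runs Build_H and halts. It has polynomial size.

The main computation never writes an auxiliary mark, so Lemma 3.2 applies whenever the nodes compared are complete. By induction on k ≤ h+1, every finished run of Buildₖ leaves its node complete, and every k-word can be produced. Indeed, step 1 creates only complete children, and step 3 visits exactly one child of each value, in increasing order.

At the root, step 1 can therefore create any finite family of (h+1)-words. Steps 2 and 3 succeed iff these words contain an accepting computation. So the program accepts iff the machine does. With Proposition 3.1, this proves Theorem 1(a). ∎

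## 4. Quasimodels and the non-transitive upper bound

Fix Λ as in Theorem 1, and a model M satisfying Λ that refutes φ at w₀. Let Σ consist of the subformulas of φ and of ◇⊤, where ⊤ = ⊥ → ⊥. Let n = |Σ|, and let d be the largest modal depth in Σ. The *type* t(x) of a point x is the set of formulas of Σ true at x.

Consider a set of *nodes* with a binary relation R. Each node z has a *rank* rk(z) ∈ {0,…,d} and a label t(z), which is the type of some point of M. A *simulation* is a relation Z such that z Z z′ implies:

- t(z) ⊆ t(z′) and rk(z) = rk(z′);
- whenever z R_δ u, there is u′ with z′ R_δ u′ and u Z u′.

Let ≼ be the greatest simulation. It is a preorder and satisfies (C).

The structure is a *quasimodel* if some node of rank d omits φ from its type and the following conditions hold for formulas of Σ. Conditions (Q2)–(Q4) are required only when rk(z) ≥ 1.

- **(Q1)** If A → B ∉ t(z), then some z′ ≽ z has A ∈ t(z′) and B ∉ t(z′).
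- **(Q2)** If z R_δ u, then rk(u) ≥ rk(z)−1. Moreover, [δ]A ∈ t(z) implies A ∈ t(u), and A ∈ t(u) implies ⟨δ⟩A ∈ t(z).
- **(Q3)** If ⟨δ⟩A ∈ t(z), then z R_δ u for some u with A ∈ t(u).
- **(Q4)** If [δ]A ∉ t(z), then z ≼ z′ R_δ u for some z′ and u with A ∉ t(u).

Take ≼ as the intuitionistic order and read the valuation off the types. A direct induction shows that z ⊨ A iff A ∈ t(z), whenever A ∈ Σ has modal depth at most rk(z). So a quasimodel refutes φ.

Our quasimodels come from *layered forests*. Each vertex of such a forest is a nonempty set of nodes of one rank. It has a direction and a *kind*, either point or cluster. A *basic δ-step* leads:

- from any node of a vertex to any node of a child of direction δ;
- from any node of a vertex of direction −δ to any node of its parent;
- from any node of a cluster vertex to any node of the same vertex.

If 4 ∉ Λ, then R consists of the basic +-steps. If 4 ∈ Λ, then R is their transitive closure.

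**Lemma 4.1.** *Suppose a layered forest with at most m vertices on each branch is a quasimodel. If Λ contains symmetry, suppose also that each R-edge carries the types of an R-edge of M. Then φ has a countermodel satisfying Λ of size at most tow(O(m+n)).*

*Proof.* The *form* of a vertex consists of its kind, direction, rank, set of types, and the set of forms of its children. Let cᵢ count the forms of height at most i, and let c = 4(d+1)·2^(2ⁿ). Then c₀ ≤ c and cᵢ₊₁ ≤ c·2^(cᵢ).

Identify two vertices if the paths from their roots have the same sequence of forms. Then identify nodes of equal type within each vertex. The result has size at most tow(O(m+n)). The quotient map and its converse match basic steps, so both are simulations. Hence the quotient is a quasimodel.

Now add all loops if Λ contains reflexivity, all converse edges if it contains symmetry, and loops at rank 0 if it contains seriality. Simulations remain simulations. (Q2) survives because M satisfies Λ. Adding loops preserves transitivity. In the serial case, nodes of positive rank have successors by (Q3) for ◇⊤. ∎

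**Proof of Theorem 1(b) when 4 ∉ Λ.** Take the forest of all walks x₀ R_{δ₁} x₁ … R_{δₖ} xₖ in M with k ≤ d. Such a walk is a point vertex of rank d−k, direction δₖ (arbitrary if k = 0) and type t(xₖ).

By (C), the pointwise order on walks with the same sequence of directions is a simulation. Conditions (Q2) and (Q3) are immediate, and (Q1) and (Q4) follow by lifting walks. Apply Lemma 4.1 with m = d+1. ∎

## 5. The transitive upper bound

Now let R be transitive. By Lemma 4.1, it suffices to build a quasimodel whose branches have length elementary in n.

### 5.1 Compactness

We may assume that W is a compact Hausdorff space in which ≤, R and the sets {x : t(x) = r} are closed. To arrange this, pass to the ultrafilter extension [1, §2.5]. It replaces each relation S by the closed relation

{(u,v) : S meets X×Y for all X ∈ u and Y ∈ v}.

This operation preserves inclusion, identity, converse and composition, so it preserves (C) and Λ. A formula holds at an ultrafilter iff its truth set belongs to it.

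Put I_δ(y) = {x : x ≪_δ y}. This set is downward closed under ≤. By (C) and transitivity,

> (1) If y ≤ y′ or y ≪_δ y′, then I_δ(y) ⊆ I_δ(y′).

In particular, ≪_δ is transitive.

Suppose a preorder on a closed subset of some Wᵐ has closed principal up-sets. By compactness and Zorn's lemma, every element lies below a maximal one. This applies to the reflexive closure of R_δ. It also applies to inclusion between the sets I_δ(y), because each set {y : x ≪_δ y} is closed.

### 5.2 Clusters

A *cluster* is a finite nonempty set C ⊆ W with C×C ⊆ R. A *layer* is either a single point (of point kind) or a cluster (of cluster kind).

Between two layers, R_δ holds for some pair of points iff it holds for all pairs. The same is true of ≪_δ. We therefore apply R_δ, ≪_δ and I_δ to layers.

A layer λ′ *dominates* a set Y, written Y ⊴ λ′, if every point of Y is ≤ some point of λ′. By (1), λ ⊴ λ′ implies I_δ(λ) ⊆ I_δ(λ′).

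**Lemma 5.1 (folding).** *Let Y be finite and nonempty. Suppose x ≪_δ x′ and x ≪_δ y for all x, x′ ∈ Y. Then there is a cluster C ⊵ Y with C R_δ y.*

*Proof.* Let c₁, c₂, … list Y cyclically, and put u₀ = y. Given uⱼ with Y ⊆ I_δ(uⱼ), choose uⱼ₊₁ ≥ cⱼ₊₁ with uⱼ₊₁ R_δ uⱼ. By (1), Y ⊆ I_δ(cⱼ₊₁) ⊆ I_δ(uⱼ₊₁), so the construction continues.

For c ∈ Y, let c* be an accumulation point of the subsequence of those uⱼ with cⱼ = c. Since ≤ is closed, c ≤ c*. Since uᵢ R_δ uⱼ for i > j and R is closed, c* R_δ uⱼ for every j. Using closedness again, c* R_δ e* for every e ∈ Y. Take C = {c* : c ∈ Y}. ∎

**Lemma 5.2 (lifting layers).** *If λ R_δ μ and λ ⊴ λ′, then λ′ R_δ μ′ for some layer μ′ ⊵ μ of the same kind as μ.*

*Proof.* We have μ ⊆ I_{−δ}(λ) ⊆ I_{−δ}(λ′). If μ is a point, this is the claim. If μ is a cluster, apply Lemma 5.1 in direction −δ. ∎

Let r be a type. A cluster C *splits at r* if C ≪₊ v and C ≪₋ v for some point v of type r. By Lemma 5.1, there are then clusters C₁, C₂ ⊵ C with C₁ R v R C₂.

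A family 𝒞 of clusters is *r-tight* if it is upward closed under ⊴ and has the following property: whenever E ∈ 𝒞 splits at r, we have E ≪₊ E′ and E ≪₋ E′ for all E′ ∈ 𝒞.

**Lemma 5.3.** *If C splits at r, there are a point v of type r and clusters C₁, C₂ ⊵ C such that C₁ R v R C₂ and some r-tight family contains both C₁ and C₂.*

*Proof.* Among the triples with C₁, C₂ ⊵ C, t(v) = r and C₁ R v R C₂, choose one for which the pair (I₊(C₁), I₋(C₂)) is maximal under inclusion. Such a triple exists. Indeed, shrinking a cluster does not change its sets I_δ, so we may index C₁ and C₂ by the points of C, and the triples then form a closed set of tuples. Put

𝒞 = {clusters E ⊵ C : I₊(E) ⊇ I₊(C₁) and I₋(E) ⊇ I₋(C₂)}.

By (1), 𝒞 is upward closed and contains C₁ and C₂.

Suppose E ∈ 𝒞 splits at r. Take E₁, E₂ ⊵ E and v′ of type r with E₁ R v′ R E₂. This is one of the triples considered, and I₊(E₁) ⊇ I₊(C₁) and I₋(E₂) ⊇ I₋(C₂). By maximality, both inclusions are equalities. Hence, for every E′ ∈ 𝒞,

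E ⊆ I₊(E) ⊆ I₊(E₁) = I₊(C₁) ⊆ I₊(E′).

Symmetrically, E ⊆ I₋(E′). ∎

### 5.3 Trees and pieces

From now on, a *tree* is a finite rooted tree whose vertices each carry a layer, a direction and a rank in {0,…,d}. We use the same letter for a vertex and its layer. A child μ of λ with direction δ must satisfy λ R_δ μ and the *rank rule*:

> rk(μ) = rk(λ) if λ has direction δ, and rk(μ) = rk(λ)−1 otherwise.

The nodes of a vertex are copies of the points of its layer. If we replace a layer by one that dominates it, Lemma 5.2 lets us *lift* the rest of the tree outward from it, keeping its shape.

Put L = n(d+1)+1. A *piece* is a tree such that:

- the root is a point, branches have at most L vertices, and vertices have at most n children;
- no layer has two points of the same type;
- every ⟨ε⟩A in the type of a node of positive rank has a witness one basic ε-step away.

**Lemma 5.4.** *Every point is the root of a piece, with any prescribed direction and rank at the root.*

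*Proof.* Whenever a vertex λ of positive rank has a formula ⟨ε⟩A with no witness inside λ, choose an R_ε-maximal y in the closed set {y : λ R_ε y and A ∈ t(y)}. Add a child of direction ε. If y is irreflexive, the child is the point y. Otherwise it is a cluster containing y, with one point for each type found among the points mutually R-related to y.

Suppose ⟨ε⟩A holds at this child, or at a descendant reached from it through ε-children. By the maximality of y, that vertex is mutually related to y. It is thus a cluster containing a witness. So no formula is used twice along a stretch of one direction. Each change of direction lowers the rank, so branches have at most L vertices. ∎

The *class* of a piece is its isomorphism type after points are replaced by their types. The number K of classes is elementary in n. The direction and rank of a class are those of its root. The set X_κ of roots of pieces of class κ is closed, since it is a projection of a closed set of tuples.

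A class κ of direction δ *fits* at a vertex λ if attaching it there obeys the rank rule. It is *available* at λ if it fits and

> (2) λ ≪_δ y for some y ∈ X_κ, and y₀ ≪_{−δ} λ for some y₀ ∈ X_κ.

The *completion* of a tree attaches to every vertex one piece of each class available there. The attaching edge need not be an edge of M. We call the attached pieces *frozen* and the original nodes *real*.

### 5.4 Admissible trees

*Terms* are given by the grammar

τ ::= C | (τ₁ v τ₂)_r,

where C is a cluster, v is a point, and the *label* r is a type. A term spells a sequence of layers that begins and ends with a cluster. We do not require t(v) = r.

A *line* in a tree is a downward path of constant direction and rank. It is either a single point or is equipped with a term that spells it.

A tree is *admissible* if it is partitioned into lines, some of which are tagged "live κ" or "dead κ" for a class κ, so that the following hold.

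- **(A1)** On each branch, every live tag occurs at most twice, every dead tag occurs at most once, and at most L consecutive lines are untagged.
- **(A2)** Nested subterms have different labels. The clusters of a subterm with label r all lie in one r-tight family.
- **(A3)** A line tagged with κ has the direction δ and the rank of κ. Let μ be its first layer. If the tag is live, then I_δ(μ) includes a maximal member of {I_δ(y) : y ∈ X_κ}. If the tag is dead, then μ ≪_δ y holds for no y ∈ X_κ.

Lifting preserves admissibility, because (A2) and (A3) survive passage to dominating layers.

By (A1), a branch meets at most (3K+1)(L+1) lines. By (A2), a line has fewer than 2^(2ⁿ+1) vertices. So branches of completions of admissible trees have length at most

> (3) (3K+1)(L+1)·2^(2ⁿ+1) + L,

which is elementary in n.

We will use one consequence of the rank rule.

> (4) Suppose κ has direction δ and fits at λ, and the path from the root to λ meets a line tagged with κ, with first vertex μ. Then all vertices from μ to λ have direction δ and the rank of κ.

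Indeed, rk(κ) ≤ rk(λ) ≤ rk(μ) = rk(κ), so the rank never drops along this path.

Let Q be the disjoint union of the completions of all admissible trees. We will show that Q is a quasimodel.

### 5.5 The main lemma

**Lemma 5.5.** *Let P be admissible, and let z be a real node in the vertex λ, with underlying point x.*

*(a) If x ≤ v, then z ≼ z′ for some node z′ of Q with t(z′) = t(v).*

*(b) Let κ have direction δ and fit at λ, and suppose λ ≪_δ y for some y ∈ X_κ. Then some admissible tree contains a real piece of class κ whose root u satisfies z ≼ z′ R_δ u for some z′. If κ is available at λ, every node of the frozen κ-piece at λ is ≼ the corresponding node of this real piece.*

*Proof.* In each case we build an admissible tree P′. We give every vertex of P an *image* in P′ that dominates it and has the same direction and rank. Clusters have clusters as images. Unless stated otherwise, the image of a vertex is its lift. Frozen pieces and the simulation are treated at the end.

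**Part (a), when λ is a point.** Replace x by v and lift the tree.

**Part (a), when λ is a cluster C.** Let δ be the direction of its line, and put r = t(v). By (1), C ≪₊ v and C ≪₋ v, so C splits at r. We choose a subterm τ containing this occurrence of C, together with clusters C₁ R_δ v R_δ C₂.

*Case 1: no subterm containing C has label r.* Let τ = C. Take C₁, C₂ and a new point v of type r from Lemma 5.3, exchanging C₁ and C₂ if δ = −.

*Case 2: a subterm τ containing C has label r.* Let E and E′ be its first and last clusters. Tightness gives C ≪_δ E. Hence all points in the layers from E to C are mutually ≪_δ-related, and they are all ≪_δ v. Lemma 5.1 gives a cluster C₁ that dominates them, with C₁ R_δ v. Symmetrically, C ≪_{−δ} E′ gives a cluster C₂ that dominates the layers from C to E′, with v R_δ C₂.

In both cases, replace τ by (C₁ v C₂)_r. The vertices of τ before C have image C₁, and those after C have image C₂. The vertex C has both as images.

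Reattach each neighbour of τ to the image of the vertex it was adjacent to. For a neighbour of C, use C₂ if it is a δ-step from C, and C₁ otherwise. Then lift the rest of the tree outward.

Since C₁ and C₂ dominate C, they belong to every tight family that contained C. In Case 1, Lemma 5.3 supplies the family for the new subterm. So (A2) holds. The tree of lines is unchanged, so (A1) holds. The first layer of each line is replaced by one that dominates it, so (A3) holds. The required node z′ will be the middle node v.

**Part (b).** Choose y ∈ X_κ with λ ≪_δ y such that I_δ(y) is maximal in {I_δ(y′) : y′ ∈ X_κ}. We will attach a κ-piece with root y. Each of its vertices becomes a line, and its root line is tagged "live κ". This tag satisfies (A3).

*Case 1: the path to λ meets no line tagged "live κ".* There is a layer λ′ ⊵ λ of the same kind with λ′ R_δ y; for a cluster, use Lemma 5.1. Replace λ by λ′, lift the tree, and attach the piece at λ′. The result is admissible.

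*Case 2: the path meets such a line.* Let μ be the first vertex of the highest one. By (4), the path from μ to λ has direction δ. By (1), every vertex ν on it satisfies

I_δ(μ) ⊆ I_δ(ν) ⊆ I_δ(y) and ν ⊆ I_δ(y).

By (A3), I_δ(μ) includes a maximal member of {I_δ(y′) : y′ ∈ X_κ}. So the three sets I_δ(μ), I_δ(ν) and I_δ(y) are equal. All points on the path are therefore mutually ≪_δ-related. Lemma 5.1 gives a cluster C that dominates the whole path, with C R_δ y.

Replace μ by C and lift the tree. If μ was a point, it was a whole line, and that line is now the term C. For every subtree that hangs from the path in direction −δ, attach a further lifted copy at C. Finally attach the new piece at C. The vertices of the path have image C, and the vertices of the copied subtrees have their copies as images.

The copied subtrees consist of whole lines. A branch through a copy meets a subsequence of the lines of an old branch, and the omitted lines come directly after the tagged line of μ. A branch through the new piece has the tag "live κ" exactly twice. So the result is admissible.

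**Frozen pieces.** Let a class θ of direction ε be available at a vertex ν of P. Let ν′ be the image of ν. If there are two images, take the one assigned to ε-neighbours of ν.

If θ is available at ν′, the image of the frozen θ-piece at ν is the frozen θ-piece at ν′.

Suppose it is not. The class θ still fits at ν′, and the second half of (2) persists by (1). So the first half fails: ν′ ≪_ε y holds for no y ∈ X_θ. The second half gives y₀ ∈ X_θ and y₁ ≥ y₀ with ν′ R_ε y₁. Lift a θ-piece with root y₀ to a tree with root y₁, and attach it at ν′ as a real subtree. This is the image of the frozen piece. Make each of its vertices a line, and tag the root line "dead θ".

Condition (A3) holds, since y₁ ≪_ε y would imply ν′ ≪_ε y.

For (A1), note that the path to ν in P has no tag "dead θ". Otherwise (4) and (A3) would contradict the availability of θ at ν. Every tag on the path to ν′ occurs on the path to ν, so the new tag is the only one of its kind on its branch. The subtrees added in this step lie on different branches, so we may add them all.

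**The simulation.** Relate each node of the completion of P to every node of equal or larger type in an image of its vertex. Since images dominate, every node is related to some node in each image. The constructions ensure the following:

> If ν′ is an image of ν and a basic ε-step leads from ν to ξ, then ν′ R_ε ξ′ in Q for some image ξ′ of ξ.

For lifted, reattached and copied edges this is immediate. A step between vertices with a common image stays inside that image, which is a cluster. In the splitting of C, each of C₁, v and C₂ is R_δ-related to C₂ and R_{−δ}-related to C₁. This handles all steps from C, and shows that we may also relate z to the middle node v. In Case 2 of (b), the δ-children hanging from the path are connected to C through the lifted path.

So the relation matches basic steps. It therefore matches sequences of them and is a simulation. This proves (a).

In (b), the root of the new piece is a δ-child of the image of λ, which gives z ≼ z′ R_δ u. For the same reason, we may also relate the frozen κ-piece at λ node by node to the new piece. ∎

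### 5.6 Q is a quasimodel

The tree consisting of the single point w₀, with rank d, is admissible. Its type omits φ.

**(Q1) and (Q4).** By Lemma 5.5(b), every frozen node is ≼ a real node of the same type. So it suffices to consider real nodes. Then (Q1) follows from Lemma 5.5(a). For (Q4), suppose [δ]A ∉ t(x). Choose y with x ≪_δ y and A ∉ t(y). Apply Lemma 5.5(b) to the class of a fitting piece of direction δ with root y.

**(Q3).** Frozen nodes have witnesses within their pieces. For a real node, take a witness y in M. The class of a fitting piece of the required direction with root y is available, with y₀ = y in (2).

**(Q2).** Ignoring steps inside clusters, a sequence of basic δ-steps first moves towards the root and then away from it through vertices of direction δ. So the rank drops at most once.

For types r and r′, write r ◁_δ r′ if the following hold for formulas of Σ:

1. [δ]A ∈ r implies A ∈ r′ and [δ]A ∈ r′;
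2. if A ∈ r′ or ⟨δ⟩A ∈ r′, then ⟨δ⟩A ∈ r.

This relation is transitive, so it suffices to check it on basic steps. For the pair (t(x), t(y)), condition 1 follows from x ≪_δ y, and condition 2 follows from y ≪_{−δ} x. Both hold when x R_δ y in M.

The only other basic steps cross an edge that attaches a frozen piece. All points of X_κ have the same type, so the two halves of (2) give both conditions, whichever way the edge is crossed.

Thus Q is a quasimodel. Its branches are bounded by (3), and Lemma 4.1 completes the proof of Theorem 1(b). ∎

## 6. Proof of Theorem 2

We use the fact that EXPSPACE equals alternating exponential time [2].

**Lower bound.** Consider an alternating machine that halts on a given input in fewer than 2ᵐ steps, where m is polynomial in the input length. By Proposition 3.1, it suffices to simulate it by a program of polynomial size with H = 1.

The program first creates any number of children of the root. On each it writes an address (i,j), a pair of m-bit numbers, using one of two marks for each bit. When exactly one child is marked a, a routine at any child can read the marked child's bits by moving up and down. Hence tests of polynomial size can compare two addresses by equality and successor.

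The program then moves to a child with address (0,0) and jumps through the addresses in lexicographic order. At (i,j) it writes the content of tape cell j at time i. The content of the scanned cell includes the machine state and the transition to be taken. That transition is chosen by alternative rules in existential states, and by "and" rules in universal states.

The rest of the content is determined by the input if i = 0, and otherwise by at most three cells of row i−1. The program guesses these cells and verifies each in a separate conjunct: write a, move up, move down, compare addresses, and read.

Along each branch of a derivation, every address receives a content at most once, so these verifications are correct. The program halts on reaching an accepting machine state. It accepts iff the machine does.

**Upper bound.** Let Σ be the set of the n subformulas of φ. Call a nonempty set X of subsets of Σ *coherent* if every r ∈ X satisfies the following:

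- r omits ⊥, respects ∧ and ∨, and is closed under modus ponens;
- ◇A ∈ r iff A belongs to some member of X;
- if □A ∈ r, then A belongs to every member of X.

Write X ⊑ Y if every member of X is included in a member of Y. Strict ⊑-chains have length at most 2ⁿ.

Recursively, call a coherent X *good* if the following holds. For every r ∈ X and every formula A → B or □A in Σ∖r, there are Y and r′ ∈ Y with r ⊆ r′ such that:

- either Y = X, or Y is good and strictly ⊑-above X;
- for A → B, we have A ∈ r′ and B ∉ r′, while for □A, some member of Y omits A.

Goodness is decidable in alternating exponential time. We claim that φ ∉ IS5 iff some member of a good set omits φ.

For one direction, take as worlds the pairs (X,r) with X good and r ∈ X. Let R relate pairs with the same X, and order the pairs by ⊑ and ⊆. This is an IS5 model, and induction shows that (X,r) ⊨ A iff A ∈ r, for A ∈ Σ.

Conversely, take an IS5 countermodel. For an R-class E, let t[E] be its set of types. Let X_E be the union of all sets t[E′] that are ⊑-equivalent to t[E]. The same formulas occur in ⊑-equivalent sets, so X_E is coherent.

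If x ≤ x′ lie in classes E′ and E″, then (C) gives t[E′] ⊑ t[E″]. So X_{E″} either equals X_{E′} or is strictly above it. Downward induction along ⊑ now shows that every X_E is good. ∎
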